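\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,natbib,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\allowdisplaybreaks

\begin{document}

\title{Minimax Covariate-Adaptive Randomization:\\ Balance, Predictability and Inference}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Covariate-adaptive randomization improves balance at the cost of making assignments predictable. In this article, we determine the best balance that any sequential procedure can achieve. For an arbitrary class of functions of the covariates, the minimax mean squared imbalance over $n$ units at predictability $\rho$ is of exact order $\gamma_N^2/\rho$, where $\gamma_N$ is the largest factorization norm of the class on $N=\lfloor n\rho\rfloor$ points. Over an unlimited horizon it equals $\{1+O(\rho)\}\gamma_\infty^2/(4\rho)$. The upper bounds are attained by a new biased coin design. For every covariate sequence, in any dimension and at any allocation ratio, this design is exactly unbiased and keeps all allocation probabilities within a prescribed distance of the target. It also satisfies the covariance bound of the offline Gram--Schmidt walk, up to a factor that tends to one exponentially fast as the feedback weakens. We derive an asymptotic representation of the treatment effect estimator and a corrected test, both valid without any condition on the covariates. We also show that $q$ covariates can be asymptotically balanced if and only if $q=o(n\rho)$.

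\textbf{Keywords:} Biased coin design; Factorization norm; Minimax risk; Selection bias; Variance inflation.
\end{abstract}

\section{Introduction}\label{sec:intro}

In most clinical trials and online experiments, each unit must be assigned to a treatment before the next one arrives. Covariate-adaptive randomization (CAR) tilts each assignment so that the groups stay comparable. The tilt improves precision, but it helps an observer to guess the next assignment \citep{BH57} and it changes the distribution of the usual test statistics. In this article, we characterize how much balance is attainable, construct a procedure that attains it, and develop inference under that procedure.

Classical procedures include the biased coin of \citet{Efron71}, minimization \citep{PS75,HH12}, and designs based on optimality criteria \citep{Atk82,Smith84}. Following \citet{Shao10}, \citet{Ma20} showed that in a linear model a procedure affects inference only through the limit of its normalized covariate imbalance. For logistic models they found that the relevant quantity is the imbalance of an unknown nonlinear function of the covariates, and they asked for a procedure that makes its limit explicit and as small as possible. The general question is how well a whole class of outcome functions can be balanced.

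Later work has exposed several difficulties. The procedures of \citet{Ma24} keep finitely many features bounded in probability. However, balancing some features can inflate the variance of others \citep{Zhao24}, and under unequal allocation it can shift their means \citep{Liu25}. \citet{FM26} remove the shift asymptotically. \citet{Zhang26} removes both problems asymptotically, with an imbalance that grows as a power of $n$. \citet{TZ26} let the number $q$ of features grow. Under moment and eigenvalue conditions, they show that two families of procedures improve on the order of imbalance of complete randomization (CR) exactly when $q=o(n)$, and they prove asymptotic normality for one family when $q$ is polynomially smaller than $n$. These results concern particular procedures and independent, identically distributed (i.i.d.) covariates. The trade-off with predictability has likewise been studied mainly within particular families \citep{Smith84,Atk02,Zhang19,MR26}.

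More is known when all covariates are available in advance. The Gram--Schmidt walk design of \citet{HSSZ24} has a finite-sample covariance bound that gives both balance and robustness, and \citet{Cyt26} uses it to approach minimax rates over smoothness classes. The sequential design of \citet{Arbour22}, built on the self-balancing walk of \citet{ALS21}, has related guarantees with logarithmic losses. \citet{KRR24} and \citet{AA26} keep signed sums of bounded vectors sub-Gaussian with no such loss. Their guarantees do not address predictability, unspecified covariates or inference. Factorization norms are known to describe hereditary discrepancy, and to bound online discrepancy, up to logarithmic factors \citep{MNT20,NTU26}.

This article makes three contributions. First, we determine the minimax imbalance of sequential procedures for every function class, sample size and level of predictability, up to a constant factor (Theorem~\ref{thm:minimax}). Over an unlimited horizon we also obtain the sharp constant at low predictability. In particular, a class can be kept uniformly balanced if and only if it lies in a ball of a reproducing kernel Hilbert space with a bounded kernel. Second, we construct a sequential procedure that has the covariance bound of the Gram--Schmidt walk with no logarithmic loss, no shift, and allocation probabilities that stay close to the target (Theorem~\ref{thm:design}). Third, we obtain a corrected test for arbitrary covariate sequences (Theorem~\ref{thm:test}) and the exact limit on the number of covariates (Theorem~\ref{thm:dim}).

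Section~\ref{sec:frame} sets up the problem and defines the procedure, and Section~\ref{sec:general} states the main theorems. Section~\ref{sec:classes} treats four classes of covariates. Section~\ref{sec:test} gives the corrected test, Section~\ref{sec:nonlinear} turns to nonlinear models, and Section~\ref{sec:conc} discusses limitations. All proofs omitted from the text are in the supplementary materials at the end.

\section{General Framework}\label{sec:frame}

\subsection{Imbalance and Predictability}

Units arrive with covariates $x_1,x_2,\dots$ in a set $\X$. Let $T_t=1$ if unit $t$ is treated and $T_t=0$ otherwise. Fix a target proportion $\pi\in(0,1)$ and put $v=\pi(1-\pi)$. The imbalance of a function $f:\X\to\R$ is
\[
D_t(f)=\sum_{i=1}^t(T_i-\pi)f(x_i).
\]
When $f$ is the part of the outcome regression omitted from the working model, $D_n(f)/\sqrt n$ is, up to a constant, the term through which the procedure enters the representation of \citet{Ma20}. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|_r$ for the $L^r$ norm of a random variable, and $\|\cdot\|_P$ for the norm of $L^2(P)$.

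To compare procedures, let the covariates be i.i.d.\ with law $P$. A procedure is \emph{admissible} if $T_t$ depends only on $x_1,\dots,x_t$ and auxiliary randomness, and $\PP(T_t=1\mid x_t)=\pi$. The last condition excludes a shift; our lower bounds do not need it when $\pi=1/2$. Let $p_t^*=\PP(T_t=1\mid x_1,\dots,x_t,T_1,\dots,T_{t-1})$. The \emph{predictability} over $n$ units is
\[
\frac1n\sum_{t=1}^n\rho^{(t)},\qquad \rho^{(t)}=\frac{\E(p_t^*-\pi)^2}{v}\in[0,1].
\]
It is the fraction of the variance of the next assignment that an informed observer can explain. If $\pi=1/2$ and the predictability is $\rho$, the expected proportion of correct guesses is at most $(1+\sqrt\rho)/2$.

For a class $\F$ of functions on $\X$ and $0<\rho\le1$, the \emph{minimax imbalance} is
\[
R_n(\F,\rho)=\sup_P\ \inf\ \sup_{f\in\F}\ \max_{t\le n}\ \frac{\E D_t(f)^2}{v}.
\]
The infimum is over admissible procedures with predictability at most $\rho$, so $\rho=1$ imposes no restriction. The law $P$ ranges over finitely supported laws, which avoids any measurability condition on $\F$. The maximum over $t$ requires balance at interim analyses as well as at the end.

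For a positive semidefinite kernel $k$ on $\X$, let $\|\cdot\|_k$ be the norm of its reproducing kernel Hilbert space. All kernels in this article satisfy $k(x,x)\le1$. Define
\[
\gamma(\F)=\inf_k\sup_{f\in\F}\|f\|_k,\qquad
\gamma_N(\F)=\sup\{\gamma(\F|_S):S\subset\X\text{ has at most $N$ points}\}.
\]
For finite $\F$ and $\X$, $\gamma(\F)$ is the factorization norm $\gamma_2$ of the matrix $(f(x))$. In general $\gamma(\F)=\sup_N\gamma_N(\F)$.

\subsection{The Cascade Biased Coin Design}

The procedure takes a number $\delta>0$ and, for each $t$, a positive semidefinite $t\times t$ similarity matrix $K_t$ determined by $x_1,\dots,x_t$. The basic choice is
\begin{equation}\label{eq:kernel}
K_t(s,s')=\eps\,k(x_s,x_{s'}),
\end{equation}
where $k$ is a kernel and $\eps>0$ sets the strength of the feedback.

Put $\theta_l=2/\{l(l+1)\}$, so that $\theta_1=1$ and $\sum_{l\ge1}\theta_l=2$. Given a real sequence $\omega=(\omega_t)$, set $e^0_t=\omega_t$. For the levels $l=1,2,\dots$, define recursively in $t$
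\begin{equation}\label{eq:cascade}
\begin{aligned}
b^l_t&=\theta_l^2\sum_{s<t}K_t(t,s)u^l_s, &\qquad c^l_t&=b^l_t\text{ truncated to }[-\theta_l\delta/4,\ \theta_l\delta/4],\\
e^l_t&=b^l_t-c^l_t, & u^l_t&=e^{l-1}_t-b^l_t .
\end{aligned}
\end{equation}
Level $l$ asks for a correction $b^l_t$, receives $c^l_t$, and passes the remainder $e^l_t$ to the next level, which removes it more slowly. By induction $b^l_t=0$ for $t\le l$. Hence $h_t(\omega)=\sum_lc^l_t$ is a finite sum. It depends only on $\omega_1,\dots,\omega_{t-1}$, and $|h_t|\le\delta/2$.

The \emph{cascade biased coin design} (C-BCD) runs this recursion on two sequences $U$ and $V$. Let $U_1,U_2,\dots$ be i.i.d.\ uniform on $(-1/2,1/2)$ and independent of the units. When unit $t$ arrives, set
\begin{equation}\label{eq:design}
p_t=\pi-h_t(U)-h_t(V),\qquad T_t=\mathbf 1\{U_t>1/2-p_t\},\qquad V_t=T_t-p_t-U_t .
\end{equation}

Until the first truncation, $p_t=\pi-\sum_{s<t}K_t(t,s)(T_s-\pi)$. This is the linear rule of \citet{ALS21}, which also underlies the allocation function of \citet{Zhang26}. With fixed $\eps$, such a rule eventually asks for a probability outside $[0,1]$, and this is the source of the logarithmic losses. The higher levels and the split into two sequences remove these losses.

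\section{General Properties}\label{sec:general}

We use two assumptions. Both concern only the tuning of the procedure.

\begin{assumption}\label{as:K}
Monotone similarity: $K_t(t,t)\le\eps$, and the leading $(t-1)\times(t-1)$ block of $K_t$ is at most $K_{t-1}$ in the positive semidefinite order $\preceq$.
\end{assumption}

\begin{assumption}\label{as:eps}
Weak feedback: $0<\delta\le\min(\pi,1-\pi)$ and $0<\eps\le\delta^2/144$.
\end{assumption}

The choice \eqref{eq:kernel} always satisfies Assumption~\ref{as:K}. From now on, C-BCD is understood to satisfy both assumptions, $\pi$ and $\delta$ are fixed, and $C$ denotes a constant that depends only on $\pi$ and $\delta$. Let $T=(T_1,\dots,T_n)^\top$ and define
\[
\Lambda=\frac{\delta^2}{24\eps}\ge6,\qquad \eta=7e^{-\Lambda/2},\qquad Q(a)=a^\top\{(1-\eps)I+K_n\}^{-1}a\quad(a\in\R^n).
\]
Under \eqref{eq:kernel}, $Q(a)$ is the loss of a kernel ridge regression:
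\begin{equation}\label{eq:ridge}
Q(a)=\min_f\Big\{\frac1{1-\eps}\sum_{i=1}^n(a_i-f(x_i))^2+\frac1\eps\|f\|_k^2\Big\}.
\end{equation}

\begin{theorem}\label{thm:design}
Under C-BCD, the following hold for every $n$ and every fixed sequence $x_1,\dots,x_n$.
\begin{enumerate}
\item For each $t$, $\PP(T_t=1)=\pi$, $|p_t-\pi|\le\delta$, and $\|p_t-\pi\|_2\le\{v\eps/(2-\eps)\}^{1/2}+2\eta$.
\item The assignments satisfy
\begin{equation}\label{eq:cov}
\Cov(T)\preceq(\sqrt v+\eta)^2\{(1-\eps)I+K_n\}^{-1}.
\end{equation}
Moreover, $\|a^\top(T-\pi\mathbf 1)\|_r\le(1+r/\Lambda)^3\{2rQ(a)\}^{1/2}$ for all $a\in\R^n$ and $r\ge2$.
\item Under \eqref{eq:kernel}, $\E D_n(f)^2\le(\sqrt v+\eta)^2\|f\|_k^2/\{\eps(2-\eps)\}$.
\end{enumerate}
\end{theorem}

By part 1, no covariate is shifted, whether observed or not. By part 3, the specified features have bounded imbalance, with a bound free of $n$ and of the dimension. By \eqref{eq:cov}, the variance of every other imbalance is at most $1+C\eps$ times its value under CR. The covariates may follow any time trend, provided that they do not react to the assignments.

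Take $\pi=1/2$, $|x_i|\le1$ and $k(x,x')=x^\top x'$, and let $X$ be the covariate matrix. With $\phi=1-\eps$, \eqref{eq:cov} becomes
\[
\Cov(2T-\mathbf 1)\preceq(1+2\eta)^2\{\phi I+(1-\phi)XX^\top\}^{-1}.
\]
Apart from the factor $(1+2\eta)^2$, this is the bound that \citet{HSSZ24} prove for their offline design. The procedure is also inexpensive. With $q$ features, each level stores one $q$-vector for each sequence. By Lemma~\ref{lem:overflow} below, the expected number of levels in use after $n$ units is $O(1+\log n)$.

We now state the main result.

\begin{theorem}\label{thm:minimax}
Let $\F$ be any class of real functions on any set $\X$, and let $0<\rho\le1$.
\begin{enumerate}
\item If $N=\lfloor n\rho\rfloor\ge1$, then
\[
\frac{\gamma_N(\F)^2}{9\rho}\le R_n(\F,\rho)\le C\,\frac{\gamma_N(\F)^2}{\rho}.
\]
\item Over an unlimited horizon,
\[
\frac{\gamma(\F)^2}{4\rho}\le\sup_nR_n(\F,\rho)\le(1+C\rho)\,\frac{\gamma(\F)^2}{4\rho}.
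\]
\end{enumerate}
Both upper bounds are attained by C-BCD with \eqref{eq:kernel} and $\eps\le2\rho$. In part 1 the kernel may depend on $n$ and $P$. In part 2 it depends on neither, and the bound holds for every fixed covariate sequence.
\end{theorem}

Three consequences follow. (i) Some sequential procedure keeps the mean squared imbalance bounded, uniformly over $\F$ and over covariate laws, if and only if $\gamma(\F)<\infty$. (ii) Balancing a suitable kernel is optimal up to a constant, even when $\F$ has no Hilbert space structure. (iii) A trial with $n$ units and predictability $\rho$ has the same normalized imbalance $R_n/n$, up to constants, as an unrestricted trial with $n\rho$ units.

The next theorem connects C-BCD with CR. Let $L$ be the strictly lower triangular $n\times n$ matrix with $L_{ts}=K_t(t,s)$ for $s<t$, and put
\[
M=(I+L)^{-1},\qquad A=I-M.
\]
The vector $\tilde a=M^\top a$ solves $\tilde a_i=a_i-\sum_{t>i}K_t(t,i)\tilde a_t$. Thus $M^\top a$ and $A^\top a$ are the residuals and fitted values of a one-pass regression of $a$ on the covariates, run backward in time.

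\begin{theorem}\label{thm:rep}
Let $T_i^0=\mathbf 1\{U_i>1/2-\pi\}$, which are i.i.d.\ Bernoulli$(\pi)$. Under C-BCD, for all fixed covariates and all $a\in\R^n$, we have $|M^\top a|^2\le Q(a)$ and
\[
\Big\|\sum_{i=1}^na_i(T_i-\pi)-\sum_{i=1}^n(M^\top a)_i(T^0_i-\pi)\Big\|_2\le C\eps^{1/4}Q(a)^{1/2}.
\]
\end{theorem}

An unadjusted statistic under C-BCD therefore behaves like a regression-adjusted statistic under CR, with an error bound that does not involve the dimension.

\section{Properties for Several Classes of Covariates}\label{sec:classes}

For lower bounds on $\gamma$ we use the duality formula of \citet{LSS08}. For finite $\F$ and $\X$, it reads
\begin{equation}\label{eq:dual}
\gamma(\F)=\max_{\mu,P}\sum_j\sqrt{\lambda_j},
\end{equation}
where $\mu$ and $P$ range over probability laws on $\F$ and $\X$, and the $\sqrt{\lambda_j}$ are the singular values of the matrix $(\mu(f)^{1/2}f(x)P(x)^{1/2})$. Equivalently, the $\lambda_j$ are the eigenvalues of $\sum_f\mu(f)\,f\otimes f$ on $L^2(P)$. We assume $n\rho\ge1$ in the first three examples.

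\subsection{Strata and Margins}\label{sec:margins}

Let $x=(x^{(1)},\dots,x^{(J)})$ consist of factors with $m_1,\dots,m_J$ levels. Let $\F$ be the class of additive functions $\sum_jf_j(x^{(j)})$ with $|f_j|\le w_j$. Then
\[
\sum_jw_j\frac{m_j-1}{\sqrt{m_j}}\le\gamma(\F)\le\sum_jw_j\sqrt{m_j}.
\]
For the upper bound, take $k(x,y)=\sum_j\alpha_j\mathbf 1\{x^{(j)}=y^{(j)}\}$ with $\sum_j\alpha_j=1$ and $\alpha_j\propto w_j\sqrt{m_j}$, and note that $\|f\|_k^2\le\sum_jw_j^2m_j/\alpha_j$. For the lower bound, let $P$ be uniform and give each $f_j$ independent values $\pm w_j$. Every centered function of $x^{(j)}$ is then an eigenfunction with eigenvalue $w_j^2/m_j$.

This kernel is the one behind marginal minimization with squared imbalances, and the calculation shows how the margins should be weighted in C-BCD. For one factor with $m$ strata and $w_1=1$, the constant function also has eigenvalue $1/m$. Hence $\gamma(\F)=\sqrt m$ and $\sup_nR_n=\{1+O(\rho)\}m/(4\rho)$.

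\subsection{Distribution Functions}

Let $\F=\{\mathbf 1(x\le c):c\in\R\}$. The $N\times N$ triangular matrix of ones has factorization norm of order $\log(1+N)$ \citep{MNT20}. Hence
\[
R_n(\F,\rho)\asymp\rho^{-1}\log^2(1+n\rho).
\]
No procedure keeps the imbalance bounded uniformly over all cut points and all laws of a single ordered covariate.

\subsection{H\"older Functions}

Let $\F$ consist of the functions on $[0,1]^d$ with $|f|\le1$ and $|f(x)-f(y)|\le\|x-y\|_\infty^s$, where $0<s\le1$ and $2s<d$. With constants that may depend on $s$ and $d$,
\[
R_n(\F,\rho)/n\asymp(n\rho)^{-2s/d}.
\]
Indeed, $N$ points of a regular grid carry all sign patterns with amplitude of order $N^{-s/d}$, so $\gamma_N\gtrsim N^{1/2-s/d}$. Conversely, let $f_j$ be constant on the dyadic cubes of side $2^{-j}$ and agree with $f$ at their centers. Then $f_J=f_0+\sum_{j=1}^J(f_j-f_{j-1})$ is additive in the sense of Section~\ref{sec:margins}, with $m_j=2^{jd}$ and $w_j=2^{-js}$. The kernel given there has $\|f_J\|_k\lesssim2^{J(d/2-s)}$, and $|f-f_J|\le2^{-Js}$. Now apply \eqref{eq:ridge} and \eqref{eq:cov} with $2^{Jd}\asymp n\rho$ and $\eps$ a small multiple of $\rho$.

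This kernel does not depend on $P$. For fixed $\rho$, the rate equals the offline minimax rate found by \citet{Cyt26}.

\subsection{A Growing Number of Covariates}

Let $x_i\in\R^q$ and $S_t=\sum_{i\le t}x_ix_i^\top$, with Moore--Penrose inverse $S_t^+$. For $\kappa>0$, put
\begin{equation}\label{eq:atk}
I_t=\mathbf 1\{\kappa\,x_t^\top S_t^+x_t\le\eps\},\qquad K_t(s,s')=\kappa\,I_sI_{s'}\,x_s^\top S_t^+x_{s'} .
\end{equation}
This choice is invariant under invertible linear maps of the covariates, like the design of \citet{Atk82}. Let the $x_i$ be i.i.d.\ from a law $P_n$ with a finite nonsingular second moment matrix, where $q=q_n$. Let $\F_n$ be the class of linear functions with $\|f\|_{P_n}=1$.

\begin{theorem}\label{thm:dim}
Suppose that the variables $f(x_1)^2$, for $f\in\F_n$ and $n\ge1$, are uniformly integrable. Let $0<\rho_n\le1$. Admissible procedures with predictability at most $\rho_n$ and $\sup_{f\in\F_n}\E D_n(f)^2=o(n)$ exist if and only if $q=o(n\rho_n)$.

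In that case, for large $n$, one may use C-BCD with \eqref{eq:atk}, where $\eps\to0$ and $\kappa$ depend only on $(n,q,\rho_n)$. If the pairs $(x_i,a_i)$ are i.i.d.\ and $\E a_1^2=O(1)$, this procedure has
\begin{equation}\label{eq:ols}
\E Q(a)/n\le\min_\beta\E(a_1-\beta^\top x_1)^2+o(1).
\end{equation}
\end{theorem}

Whenever $q=o(n)$, the full gain of linear adjustment is thus available by design, with vanishing predictability. No eigenvalue bound or higher moment is needed.

\section{A Corrected Test}\label{sec:test}

We now regard the covariates and the potential outcomes $y_j=(Y_i(j))_{i\le n}$, $j=0,1$, as fixed arrays that may change with $n$. The observed outcome is $Y_i=Y_i(T_i)$, and the target is $\tau_n=n^{-1}\sum_i\{Y_i(1)-Y_i(0)\}$. Let $\hat y_1=(T_iY_i/\pi)_i$ and $\hat y_0=((1-T_i)Y_i/(1-\pi))_i$. The estimator $\hat\tau=n^{-1}\mathbf 1^\top(\hat y_1-\hat y_0)$ satisfies
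\begin{equation}\label{eq:ht}
\hat\tau-\tau_n=\frac1n a^\top(T-\pi\mathbf 1),\qquad a=\frac{y_1}\pi+\frac{y_0}{1-\pi},
\end{equation}
so it is exactly unbiased under C-BCD. Define
\[
\sigma_n^2=\frac vn|M^\top a|^2\le\frac vnQ(a),\qquad
\Delta_n^2=\frac1n|M^\top(y_1-y_0)|^2\le\frac1nQ(y_1-y_0).
\]
A variance estimator that ignores the design ignores the reduction from $|a|^2$ to $|M^\top a|^2$. We correct for it with the fitted values $\hat m_j=A^\top\hat y_j$:
\[
\hat\sigma^2=\frac1n\sum_{i=1}^n\Big\{\frac{T_i(Y_i-\hat m_{1i})^2}{\pi^2}+\frac{(1-T_i)(Y_i-\hat m_{0i})^2}{(1-\pi)^2}\Big\},\qquad S=\frac{\sqrt n\,\hat\tau}{\hat\sigma}.
\]

\begin{theorem}\label{thm:test}
Use C-BCD with $\eps=\eps_n\to0$. Suppose that $|y_j|^2=O(n)$ and $\max_iY_i(j)^2=o(n)$ for $j=0,1$. Then $\hat\sigma^2=\sigma_n^2+\Delta_n^2+o_P(1)$. If also $\liminf\sigma_n>0$, the following hold.
\begin{enumerate}
\item $\sqrt n(\hat\tau-\tau_n)/\sigma_n\overset d\to N(0,1)$.
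\item When $\tau_n=0$, $\limsup\PP(|S|>z_{1-\alpha/2})\le\alpha$.
\item When $\tau_n=b/\sqrt n$ for a fixed $b\in\R$ and $\Delta_n\to0$,
\[
\PP(|S|>z_{1-\alpha/2})=\Phi(-z_{1-\alpha/2}+b/\sigma_n)+\Phi(-z_{1-\alpha/2}-b/\sigma_n)+o(1).
\]
\end{enumerate}
Here $\Phi$ is the standard normal distribution function and $z_u=\Phi^{-1}(u)$. If $Q(\mathbf 1)=o(n)$, then $\hat\tau$ may be replaced by the difference in sample means.
\end{theorem}

The theorem places no condition on the covariates, their number or their order of arrival, and $\eps_n$ may tend to zero arbitrarily slowly. The term $\Delta_n^2$ is Neyman's term for the heterogeneity of the treatment effect that the covariates leave unexplained. It vanishes under the sharp null hypothesis and tends to zero under constant local alternatives.

\section{Extension to Nonlinear Models}\label{sec:nonlinear}

We return to the question of \citet{Ma20} on logistic models. Let $(x_i,Y_i(1),Y_i(0))$ be i.i.d.\ from a fixed law with $\E Y(j)^2<\infty$ and covariate law $P$. Put $\mu_j(x)=\E\{Y(j)\mid x\}$ and $\tau=\E\{Y(1)-Y(0)\}$. The efficiency bound of \citet{Hahn98} is
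\[
V^*=\frac{\E\Var\{Y(1)\mid x\}}\pi+\frac{\E\Var\{Y(0)\mid x\}}{1-\pi}+\Var\{\mu_1(x)-\mu_0(x)\}.
\]

\begin{corollary}\label{cor:nonlinear}
Use C-BCD with \eqref{eq:kernel}, $\eps_n\to0$ and $n\eps_n\to\infty$. Let $k$ be a measurable kernel whose Hilbert space is dense in $L^2(P)$. Then $\E D_n(f)^2=o(n)$ for every $f\in L^2(P)$. Moreover, $\sqrt n(\hat\tau-\tau)\overset d\to N(0,V^*)$, and $\hat\sigma^2+n^{-1}|\hat m_1-\hat m_0-\hat\tau\mathbf 1|^2\overset p\to V^*$.
\end{corollary}

The Gaussian kernel on $\R^d$ qualifies for every $P$. Under the logistic model, Assumption~3 of \citet{Ma20} then holds with limit zero, whatever the regression coefficients. The variance $V^*$ is also attained offline by matched pairs \citep{BRS22}. Here it is attained sequentially, with predictability tending to zero.

\section{Conclusion}\label{sec:conc}

One quantity, the factorization norm on $n\rho$ points, determines how well a class of outcome functions can be balanced sequentially. C-BCD attains this limit while remaining unbiased, robust to unspecified covariates and amenable to exact large-sample inference.

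The results have three limitations. First, the kernel in part 1 of Theorem~\ref{thm:minimax} may use the covariate law. This is unnecessary in part 2, for H\"older classes and in Theorem~\ref{thm:dim}, but we do not know whether it can be avoided for every class. Second, $R_n$ measures balance at all interim times, and we do not characterize the best balance at a single prespecified time. Third, the constant in Assumption~\ref{as:eps} has not been optimized and is conservative for small trials. The procedure is well defined and exactly unbiased for every $\eps$, but its performance at larger values calls for numerical study, which we have not carried out.

\section*{Supplementary Materials}

\subsection*{S.1\quad Three Lemmas}

Fix the covariates. Part (a) of the first lemma is a form of the energy inequality for the least-mean-squares filter \citep{HSK96}. Part (b) adapts the covariance induction of \citet{ALS21}.

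\begin{lemma}\label{lem:linear}
Let Assumption~\ref{as:K} hold with $\eps<1$.
\begin{enumerate}
\item[(a)] $A$ has operator norm at most one, its columns have squared norm at most $\eps$, and $|M^\top a|^2\le Q(a)$ for all $a$.
\item[(b)] The rows of $A$ have squared norm at most $\eps/(2-\eps)$, and $|M^\top K_nz|^2\le z^\top K_nz/(2-\eps)$ for all $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $g\in\R^n$, let $u=Mg$ and $b=Lu=Ag$, so that $g=u+b$.

(a) Put $\mathcal E_t=\sum_{s,s'\le t}K_t(s,s')u_su_{s'}$. Assumption~\ref{as:K} gives $\mathcal E_t\le\mathcal E_{t-1}+2u_tb_t+\eps u_t^2$. Hence $g_t^2\ge(1-\eps)u_t^2+b_t^2+\mathcal E_t-\mathcal E_{t-1}$. Summing over $t$,
\[
|g|^2\ge u^\top\{(1-\eps)I+K_n\}u+|Ag|^2 .
\]
This gives $|Ag|\le|g|$ and, by the Cauchy--Schwarz inequality, $a^\top Mg\le Q(a)^{1/2}|g|$. If $g$ is the $i$th unit vector, then $u_i=1$, so $|Ag|^2\le\eps$.

(b) Let $g$ be standard normal. Write $K_t$ as the Gram matrix of vectors $\phi^t_1,\dots,\phi^t_t$, and put $W_t=\sum_{s\le t}u_s\phi^t_s$, with $W_0=0$. We show by induction that $\Cov(W_t)\preceq I/(2-\eps)$. By Assumption~\ref{as:K}, the map $\phi^{t-1}_s\mapsto\phi^t_s$, $s<t$, extends to a linear contraction. So $W'=\sum_{s<t}u_s\phi^t_s$ has covariance at most $I/(2-\eps)$. With $\phi=\phi^t_t$, we have $b_t=\phi^\top W'$ and $W_t=(I-\phi\phi^\top)W'+g_t\phi$. Since $g_t$ is independent of $W'$,
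\[
\Cov(W_t)\preceq\frac{(I-\phi\phi^\top)^2}{2-\eps}+\phi\phi^\top=\frac{I-(\eps-|\phi|^2)\phi\phi^\top}{2-\eps}\preceq\frac I{2-\eps}.
\]
The squared norm of row $t$ of $A$ is $\Var(b_t)\le\eps/(2-\eps)$. Also, $|M^\top K_nz|^2$ is the variance of $z^\top K_nu=(\sum_sz_s\phi^n_s)^\top W_n$, which is at most $z^\top K_nz/(2-\eps)$.
\end{proof}

The second lemma is the basic property of subtractive dither in quantization \citep{Sch64}. The idea of splitting an assignment among coupled walks, each with a tractable law, is used in a different form by \citet{AA26}.

\begin{lemma}\label{lem:dither}
$V_1,V_2,\dots$ are i.i.d.\ uniform on $(-1/2,1/2)$.
\end{lemma}

\begin{proof}
Condition on $U_1,\dots,U_{t-1}$. These determine $V_1,\dots,V_{t-1}$ and $p_t\in[0,1]$. The map $U_t\mapsto V_t$ reflects each of the intervals $(-1/2,1/2-p_t)$ and $(1/2-p_t,1/2)$ onto itself, so it preserves the uniform law.
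\end{proof}

The sequences $U$ and $V$ depend on each other, but we will combine them only through linearity of expectation and the triangle inequality.

Let $M_l=(I+\theta_l^2L)^{-1}$ and $A_l=I-M_l$. In vector form, \eqref{eq:cascade} says that $u^l=M_le^{l-1}$, $b^l=A_le^{l-1}$, and $e^l$ is the coordinatewise soft thresholding of $b^l$ at $\theta_l\delta/4$. The matrices $\theta_l^2K_t$ satisfy Assumption~\ref{as:K} with $\theta_l^2\eps$, and hence also with $\eps$. By Lemma~\ref{lem:linear}, $A_l$ is a contraction, its rows have squared norm at most $\theta_l^2\eps/(2-\eps)$, and
\begin{equation}\label{eq:level}
|M_l^\top a|^2\le\theta_l^{-2}Q(a),\qquad |M_l^\top K_nz|^2\le\theta_l^{-2}\,\frac{z^\top K_nz}{2-\eps}.
\end{equation}

The third lemma is the key step. It shows that the truncated remainders are small in every direction, uniformly in $n$.

\begin{lemma}\label{lem:overflow}
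Let $\omega$ be uniform on $(-1/2,1/2)^n$. Put $\nu_0=1$ and $\nu_l=\max_t\PP(|b^l_t|\ge\theta_l\delta/4)$ for $l\ge1$. For all $l\ge0$, $r\ge2$ and $a\in\R^n$,
\[
\|a^\top e^l\|_r\le\sqrt{r/2}\;\nu_l^{1/r}|a|,\qquad \nu_l\le e^{-l\Lambda}.
\]
\end{lemma}

\begin{proof}
We use the Maurey--Pisier inequality \citep[Theorem~2.2]{Pis86}. For a Lipschitz function $F$, a standard normal vector $G$ and $r\ge2$, it gives
\[
\|F(G)-\E F(G)\|_r\le1.6\,\|G_1\|_r\,\big\||\nabla F(G)|\big\|_r .
\]
Write $\omega_t=\Phi(G_t)-1/2$. Since $\Phi'\le0.4$, $\|G_1\|_r\le\sqrt r$ and $0.64<2^{-1/2}$, every Lipschitz $F$ satisfies
\begin{equation}\label{eq:poincare}
\|F(\omega)-\E F(\omega)\|_r\le\sqrt{r/2}\,\big\||\nabla F(\omega)|\big\|_r .
\end{equation}

The map $\omega\mapsto e^l$ is a composition of odd $1$-Lipschitz maps. So $F=a^\top e^l$ is Lipschitz and has mean zero. For $l=0$, the first claim is \eqref{eq:poincare}. For $l\ge1$, let $\mathcal J$ be the set of $t$ with $|b^l_t(\omega)|\ge\theta_l\delta/4$. The coordinates of $e^l$ outside $\mathcal J$ vanish in a neighborhood of $\omega$. Hence $|\nabla F(\omega)|^2\le\sum_{t\in\mathcal J}a_t^2$ wherever the gradient exists. Minkowski's inequality in $L^{r/2}$ gives
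\[
\big\||\nabla F|\big\|_r^2\le\sum_ta_t^2\,\PP(t\in\mathcal J)^{2/r}\le\nu_l^{2/r}|a|^2 ,
\]
and the first claim follows from \eqref{eq:poincare}.

Now apply the first claim at level $l-1$, with $a$ equal to row $t$ of $A_l$ and $r=2\Lambda$. By Markov's inequality,
\[
\nu_l\le\Big\{\Lambda\cdot\frac{\theta_l^2\eps}{2-\eps}\cdot\frac{16}{\theta_l^2\delta^2}\Big\}^{\Lambda}\nu_{l-1}
=\Big\{\frac{2}{3(2-\eps)}\Big\}^{\Lambda}\nu_{l-1}\le e^{-\Lambda}\nu_{l-1},
\]
because $\eps\le1/576$.
\end{proof}

\subsection*{S.2\quad Proofs of Theorems~\ref{thm:design} and \ref{thm:rep}}

\begin{proof}[Proof of Theorem~\ref{thm:design}]
The bound $|p_t-\pi|\le\delta$ holds by construction. The function $h_t$ is odd, so Lemma~\ref{lem:dither} gives $\E h_t(U)=\E h_t(V)=0$. Hence $\PP(T_t=1)=\E p_t=\pi$. The variables $g_t=U_t+V_t=T_t-p_t$ are martingale differences, and $\E g_t^2=\E\{p_t(1-p_t)\}\le v$ by Jensen's inequality.

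Since $u^l_t=e^{l-1}_t-e^l_t-c^l_t$, we have $\sum_lu^l_t=\omega_t-h_t(\omega)$. By \eqref{eq:design}, $T_t-\pi=\{U_t-h_t(U)\}+\{V_t-h_t(V)\}$. Therefore
\begin{equation}\label{eq:decomp}
T-\pi\mathbf 1=\sum_{l\ge1}M_l\{e^{l-1}(U)+e^{l-1}(V)\}=Mg+\zeta,
\end{equation}
where $\zeta$ is the sum over $l\ge2$.

Fix $a$, and let $B$ satisfy $|M_l^\top a|\le B/\theta_l$ for all $l$. Note that $\sum_{l\ge1}\theta_l^{-1}y^{l-1}=(1-y)^{-3}$ for $0<y<1$. Applying Lemma~\ref{lem:overflow} to $U$ and to $V$ gives
\begin{align}
\|a^\top(T-\pi\mathbf 1)\|_r&\le\sqrt{2r}\,(1-e^{-\Lambda/r})^{-3}B\le\sqrt{2r}\,(1+r/\Lambda)^3B,\notag\\
\|a^\top\zeta\|_2&\le2\{(1-e^{-\Lambda/2})^{-3}-1\}B\le\eta B.\label{eq:zeta}
\end{align}
The last step uses $2\{(1-y)^{-3}-1\}\le7y$ for $0<y\le e^{-3}$. Also $\|a^\top Mg\|_2\le\sqrt v\,B$, so $\|a^\top(T-\pi\mathbf 1)\|_2\le(\sqrt v+\eta)B$.

By \eqref{eq:level} we may take $B=Q(a)^{1/2}$, which proves part 2. For part 3, project $f$ onto the span of the functions $k(x_i,\cdot)$. This gives $(f(x_i))_i=K_nz$ with $z^\top K_nz\le\|f\|_k^2/\eps$. By \eqref{eq:level} we may then take $B^2=\|f\|_k^2/\{\eps(2-\eps)\}$.

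Finally, \eqref{eq:decomp} gives $p_t-\pi=T_t-\pi-g_t=-(Ag)_t+\zeta_t$. Lemma~\ref{lem:linear}(b) bounds the first term in $L^2$ by $\{v\eps/(2-\eps)\}^{1/2}$. By \eqref{eq:zeta} and $Q(a)\le|a|^2/(1-\eps)$, the second is at most $2\eta$. This completes part 1.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rep}]
The first claim is in Lemma~\ref{lem:linear}(a). The variables $g_i-(T_i^0-\pi)=(T_i-T_i^0)-(p_i-\pi)$ are martingale differences. Their variance is at most $\PP(T_i\ne T_i^0)=\E|p_i-\pi|\le\sqrt\eps+2\eta$. By \eqref{eq:decomp} and \eqref{eq:zeta}, the norm in the theorem is at most $\{(\sqrt\eps+2\eta)^{1/2}+\eta\}Q(a)^{1/2}$. It remains to note that $\eta\le C\eps^2$.
\end{proof}

\subsection*{S.3\quad Proof of Theorem~\ref{thm:minimax}}

\paragraph{Step 1: reduction to finite matrices.}
We have $\|f\|_k\le c$ if and only if the kernel $c^2k(x,x')-f(x)f(x')$ is positive semidefinite. On each finite set this is a closed condition on $k$. The kernels with $k(x,x)\le1$ form a compact set under pointwise convergence, and a kernel on a subset of $\X$ extends by zero. By the finite intersection property, $\gamma(\F)$ is the supremum of $\gamma(\F_0|_S)$ over finite $\F_0\subset\F$ and $S\subset\X$, and the infimum defining it is attained when it is finite.

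\paragraph{Step 2: lower bounds.}
Take any law $P$, orthonormal functions $\varphi_1,\dots,\varphi_m$ in $L^2(P)$, and an admissible procedure with predictability at most $\rho$. Put $s_{jt}=\E D_t(\varphi_j)^2/v$ and
\[
\beta_{jt}=v^{-1/2}\,\E\{(p^*_t-\pi)\varphi_j(x_t)\mid x_1,T_1,\dots,x_{t-1},T_{t-1}\}.
\]
Since $x_t$ is independent of the past, Bessel's inequality gives $\sum_j\E\beta_{jt}^2\le\rho^{(t)}$. Also $\E\{(T_t-\pi)^2\mid x_t\}=v$, by admissibility or trivially when $\pi=1/2$. Expanding the square yields
\begin{equation}\label{eq:rec}
s_{jt}\ge s_{j,t-1}+1-2(s_{j,t-1}\,\E\beta_{jt}^2)^{1/2}.
\end{equation}
Summing over $t$, we obtain
\begin{equation}\label{eq:sum}
n\le(ns_{jn})^{1/2}+2\sum_{t=1}^n(s_{j,t-1}\,\E\beta_{jt}^2)^{1/2}.
\end{equation}
Here we used $s_{jn}\le(ns_{jn})^{1/2}$ when $s_{jn}\le n$; otherwise \eqref{eq:sum} is trivial.

Let $N\ge1$ be any integer, let $S$ have at most $N$ points, and let $\F_0\subset\F$ be finite. Choose $\mu$ and $P$ that attain \eqref{eq:dual} for $\F_0|_S$. Let the $\varphi_j$ be the corresponding eigenfunctions, so that $m\le N$. Write $R=\sup_{f\in\F}\max_{t\le n}\E D_t(f)^2/v$ under this $P$. For all $t\le n$,
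\[
\sum_j\lambda_js_{jt}=\sum_f\mu(f)\,\E D_t(f)^2/v\le R .
\]
Multiply \eqref{eq:sum} by $\sqrt{\lambda_j}$, sum over $j$, and apply the Cauchy--Schwarz inequality. This gives $n\,\gamma(\F_0|_S)\le(nNR)^{1/2}+2(nR)^{1/2}(n\rho)^{1/2}$. Hence, for all $n$ and $N$,
\[
R_n(\F,\rho)\ge\frac{\gamma_N(\F)^2}{(2\sqrt\rho+\sqrt{N/n})^2}.
\]
Taking $N=\lfloor n\rho\rfloor$ gives the lower bound in part 1. Letting $n\to\infty$ and then $N\to\infty$ gives the one in part 2.

\paragraph{Step 3: the upper bound in part 2.}
C-BCD is admissible by Theorem~\ref{thm:design}, and $p^*_t$ is a conditional expectation of $p_t$. Since $\eta\le C\eps^2$, that theorem gives a constant $C_1$ such that
\begin{equation}\label{eq:both}
\rho^{(t)}\le\frac\eps2(1+C_1\eps)\qquad\text{and, under \eqref{eq:kernel},}\qquad \frac{\E D_t(f)^2}v\le\frac{1+C_1\eps}{2\eps}\|f\|_k^2 .
\end{equation}
Put $C_2=\max(2C_1,288/\delta^2)$ and $\eps=2\rho/(1+C_2\rho)$. Then Assumption~\ref{as:eps} holds and $\rho^{(t)}\le\rho$. With a kernel that attains $\gamma(\F)$, the second bound is at most $(1+C_2\rho)^2\gamma(\F)^2/(4\rho)$, as required.

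\paragraph{Step 4: the upper bound in part 1.}
Write $\gamma_N=\gamma_N(\F)$; we may assume $0<\gamma_N<\infty$. Fix $P$ and restrict all functions to its support. We claim that there are a kernel $k$ and, for each $f\in\F$, a function $\tilde f$ such that
\begin{equation}\label{eq:approx}
\|\tilde f\|_k\le6\gamma_N,\qquad \|f-\tilde f\|_P\le6\gamma_N/\sqrt N .
\end{equation}
Given the claim, take $\eps$ as in Step 3. By \eqref{eq:ridge} and \eqref{eq:cov}, for $t\le n$,
\[
\E D_t(f)^2/v\le C\gamma_N^2(n/N+1/\eps)\le C\gamma_N^2/\rho .
\]

To prove the claim, note that $\F$ is bounded, since $|f(x)|\le\gamma_N$. It therefore has a finite subclass $\F_0$ that approximates each member uniformly within $\gamma_N/(2\sqrt N)$. On arrays $B=(B_f(x))$ indexed by $\F_0$ and the support of $P$, define the norm
\[
\|B\|_*=\min_{B=G+H}\Big\{\gamma(G)+\sqrt N\max_f\|H_f\|_P\Big\},
\]
where $\gamma(G)$ is the factorization norm of the matrix $G$. It suffices to show that the array $B^0=(f(x))$ has $\|B^0\|_*\le5.4\gamma_N$.

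By the Hahn--Banach theorem, there are functions $z_f$ such that $\ell(B)=\sum_f\int z_fB_f\,dP$ satisfies $\ell(B^0)=\|B^0\|_*$ and $\ell(B)\le\|B\|_*$ for all $B$. For $\sigma\in\{\pm1\}^{\F_0}$, put $z_\sigma=\sum_f\sigma_fz_f$. Test $\ell$ on the array $\sigma_f\,\mathrm{sign}\,z_\sigma(x)$, whose factorization norm is at most one, and on the array $z_f/\|z_f\|_P$, with $0/0=0$. This gives
\[
\max_\sigma\int|z_\sigma|\,dP\le1,\qquad \sum_f\|z_f\|_P\le\sqrt N .
\]

Let $x_1,\dots,x_N$ be i.i.d.\ from $P$. Grothendieck's inequality, with the constant of \citet{Kri79}, states that $\sum_{f,i}Z_{fi}G_{fi}\le1.8\,\gamma(G)\max_\sigma\sum_i|\sum_f\sigma_fZ_{fi}|$ for real matrices $Z$ and $G$. Therefore
\[
\|B^0\|_*=\E\,\frac1N\sum_{i,f}z_f(x_i)f(x_i)\le1.8\,\gamma_N\,\E\max_\sigma\frac1N\sum_i|z_\sigma(x_i)| .
\]
We bound the last expectation as \citet{RV07} bound the cut norm of a random submatrix. Let $\chi_i$ be independent random signs. Use symmetrization, and then the contraction principle in its form without outer absolute values \citep[proof of Theorem~4.12]{LT91}:
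\begin{align*}
\E\max_\sigma\frac1N\sum_i|z_\sigma(x_i)|
&\le1+\frac2N\E\max_\sigma\sum_i\chi_i|z_\sigma(x_i)|
\le1+\frac2N\E\max_\sigma\sum_i\chi_iz_\sigma(x_i)\\
&=1+\frac2N\sum_f\E\Big|\sum_i\chi_iz_f(x_i)\Big|
\le1+\frac2{\sqrt N}\sum_f\|z_f\|_P\le3 .
\end{align*}
Thus $\|B^0\|_*\le5.4\gamma_N$, which proves \eqref{eq:approx} and the theorem. \qed

\subsection*{S.4\quad Proof of Theorem~\ref{thm:dim}}

\paragraph{Necessity.}
Apply \eqref{eq:rec} to $q$ orthonormal linear functions, and put $s_t=q^{-1}\sum_js_{jt}$. By the Cauchy--Schwarz inequality, $s_t\ge s_{t-1}+1-2(s_{t-1}\rho^{(t)}/q)^{1/2}$. Let $m=\max(s_n,1)$ and $w_t=1/\{2(m+n-t)\}$. Since $m\ge1$, we have $w_t-w_t^2\ge w_{t-1}$. Hence
\[
w_ts_t+\rho^{(t)}/q\ge(w_t-w_t^2)s_{t-1}+w_t\ge w_{t-1}s_{t-1}+w_t .
\]
Summing over $t$ gives $1/2+n\rho_n/q\ge\frac12\log(1+n/m)$. If $s_n=o(n)$, the right side tends to infinity, so $q=o(n\rho_n)$.

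\paragraph{Sufficiency.}
For $w$ in the span of $x_1,\dots,x_t$, we have $w^\top S_t^+w=\min\{|z|^2:\sum_{s\le t}z_sx_s=w\}$. This cannot increase with $t$, so \eqref{eq:atk} satisfies Assumption~\ref{as:K}. Put $\psi=q/(n\rho_n)\to0$, $\eps=\rho_n\psi^{1/3}$ and $\kappa=\psi^{-1/3}$. For large $n$, Assumption~\ref{as:eps} holds, and the predictability is at most $\rho_n$ by \eqref{eq:both}.

Let $H$ be the hat matrix of the $n$ units and $J=\mathrm{diag}(I_1,\dots,I_n)$, so that $K_n=\kappa JHJ$. For a linear function $f$, the vector $\mathbf f=(f(x_i))_i$ satisfies $H\mathbf f=\mathbf f$. Hence $a^\top u=(a-J\mathbf f)^\top u+\mathbf f^\top HJu$ for all $u$, and
\[
Q(a)=\sup_u\{2a^\top u-(1-\eps)|u|^2-\kappa|HJu|^2\}\le\frac{|a-J\mathbf f|^2}{1-\eps}+\frac{|\mathbf f|^2}\kappa .
\]
By exchangeability, $\E(x_t^\top S_t^+x_t)\le q/t$. Thus $\PP(I_t=0)\le\psi^{1/3}n/t$, which is at most $\psi^{1/6}$ for $t\ge\psi^{1/6}n$. Uniform integrability now gives $\E|\mathbf f-J\mathbf f|^2=o(n)\|f\|_{P_n}^2$, uniformly in linear $f$. Taking $f$ to be the best linear predictor of $a_1$ proves \eqref{eq:ols}. Taking $a=\mathbf f$ and using \eqref{eq:cov} proves $\sup_{f\in\F_n}\E D_n(f)^2=o(n)$. \qed

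\subsection*{S.5\quad Proofs of Theorem~\ref{thm:test} and Corollary~\ref{cor:nonlinear}}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
Put $m_j=A^\top y_j$ and $r_j=M^\top y_j=y_j-m_j$. By Lemma~\ref{lem:linear}(a),
\begin{equation}\label{eq:lind}
|r_j|^2=O(n),\qquad \max_i|r_{ji}|\le\max_i|Y_i(j)|+\sqrt\eps\,|y_j|=o(\sqrt n).
\end{equation}
By \eqref{eq:cov}, $\Cov(T)\preceq CI$. Since $\hat m_{1i}-m_{1i}=\pi^{-1}\sum_tA_{ti}Y_t(1)(T_t-\pi)$, and similarly for $j=0$, Lemma~\ref{lem:linear}(b) gives
\begin{equation}\label{eq:fit}
\E|\hat m_j-m_j|^2\le C\sum_tY_t(j)^2\sum_iA_{ti}^2\le C\eps|y_j|^2=o(n).
\end{equation}
Replacing $\hat m_j$ by $m_j$ therefore changes $\hat\sigma^2$ by $o_P(1)$. Next, $n^{-1}\sum_i(T_i-\pi)r_{ji}^2$ has mean zero and variance at most $Cn^{-2}\sum_ir_{ji}^4$, which tends to zero by \eqref{eq:lind}. Hence
\begin{equation}\label{eq:var}
\hat\sigma^2=\frac{|r_1|^2}{n\pi}+\frac{|r_0|^2}{n(1-\pi)}+o_P(1)=\sigma_n^2+\Delta_n^2+o_P(1),
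\end{equation}
where the last equality follows by expanding $v|r_1/\pi+r_0/(1-\pi)|^2+|r_1-r_0|^2$.

By \eqref{eq:ht} and Theorem~\ref{thm:rep}, $\sqrt n(\hat\tau-\tau_n)=n^{-1/2}\sum_i(M^\top a)_i(T_i^0-\pi)+o_P(1)$. The summands are independent, their total variance is $\sigma_n^2$, and they are uniformly $o(1)$ by \eqref{eq:lind}. Lindeberg's theorem gives part 1. Parts 2 and 3 follow from part 1 and \eqref{eq:var}.

If $Q(\mathbf 1)=o(n)$, then $\sum_iT_i=n\pi+o_P(\sqrt n)$ by \eqref{eq:cov}. Since $n^{-1}\mathbf 1^\top\hat y_j=O(1)$, the difference in means equals $\hat\tau+o_P(n^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nonlinear}]
Let $f\in L^2(P)$ and $\mathbf f=(f(x_i))_i$. By \eqref{eq:ridge}, $\limsup\E Q(\mathbf f)/n\le\|f-\tilde f\|_P^2$ whenever $\|\tilde f\|_k<\infty$. By density $\E Q(\mathbf f)=o(n)$, and \eqref{eq:cov} gives the first claim.

Write $y_j=\boldsymbol\mu_j+\xi_j$ with $\boldsymbol\mu_j=(\mu_j(x_i))_i$. Given the covariates, the entries of $\xi_j$ are independent and centered. Lemma~\ref{lem:linear}(b) then gives $\E|A^\top\xi_j|^2\le\eps\,\E|\xi_j|^2=o(n)$. Also $\E|M^\top\boldsymbol\mu_j|^2\le\E Q(\boldsymbol\mu_j)=o(n)$. Hence
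\[
\E|r_j-\xi_j|^2=\E|m_j-\boldsymbol\mu_j|^2=o(n).
\]
Applying Theorem~\ref{thm:rep} conditionally on the units and adding $\sqrt n(\tau_n-\tau)$, we obtain
\[
\sqrt n(\hat\tau-\tau)=\frac1{\sqrt n}\sum_{i=1}^n\Big\{\frac{T_i^0\xi_{1i}}\pi-\frac{(1-T_i^0)\xi_{0i}}{1-\pi}+\mu_1(x_i)-\mu_0(x_i)-\tau\Big\}+o_P(1).
\]
The summands are i.i.d.\ with mean zero and variance $V^*$. The outcome conditions of Theorem~\ref{thm:test} hold almost surely. Consistency of the variance estimator now follows from \eqref{eq:fit}, \eqref{eq:var} and the law of large numbers.
\end{proof}

\end{document}
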